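\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\tv}{\tilde\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Rm}{Rm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\title[Complete $G_2$-manifolds and volume growth]{Complete 7-manifolds of holonomy $G_2$ with volume growth of every integer order}
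\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complete 7-manifolds with holonomy equal to $G_2$ and volume growth $R^k$ for each $k=1,\dots,6$. Together with the Bryant--Salamon metrics, these realise every integer order of growth possible for a non-compact Ricci-flat 7-manifold. We know of no earlier examples with $2\le k\le5$. The main tool is an extension of the existence theorems of Joyce and of Kovalev and Nordstr\"om to arbitrary complete manifolds, whose only hypothesis is a scale-invariant $L^2$ bound. We also show that one of Joyce's compact $G_2$-manifolds can be pulled apart in up to five directions at once.
\end{abstract}

\maketitle

\section{Introduction}

A metric with holonomy $G_2$ is Ricci-flat. If it is complete and non-compact then, by theorems of Bishop and of Calabi and Yau, the volume of a ball of radius $R$ grows at most like $R^7$ and at least like $R$. We say that the growth has \emph{order $k$} if this volume lies between two positive multiples of $R^k$ for large $R$. The asymptotically conical metrics of Bryant and Salamon \cite{BS} and of Gibbons, Page and Pope \cite{GPP} have order $7$. Order $6$ is attained by the asymptotically locally conical metrics found in \cite{BGGG} and, in large numbers, by Foscolo, Haskins and Nordstr\"om \cite{FHN1,FHN2}.

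Joyce \cite{J96,J} obtained compact examples by resolving flat orbifolds $T^7/\Gamma$ and perturbing a closed $G_2$-structure with small torsion. Kovalev and Nordstr\"om \cite{KN} extended his perturbation theorem to manifolds with a cylindrical end. By resolving orbifolds $(\R\times T^6)/\Gamma$ they found exponentially asymptotically cylindrical (EAC) metrics with holonomy $G_2$, which have order $1$. Intermediate orders are familiar for holonomy $SU(2)$ and $SU(3)$, see for instance \cite{BM,Wang}, but we know of no earlier metric with holonomy exactly $G_2$ and order $2$, $3$, $4$ or $5$. In this paper we show that all these orders occur.

Our first main result, Theorem~\ref{exist}, strengthens the existence theorem \cite[Theorem~3.1]{KN}. That theorem concerns a closed $G_2$-structure $\tv$ which is exactly cylindrical on the end, with injectivity radius at least of order $s$ and curvature $O(s^{-2})$. It asks for a compactly supported 3-form $\psi$ with $d^*\psi=d^*\tv$ and
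\begin{equation}\label{old}
\norm{\psi}_{L^2}<\lambda s^4,\qquad \norm{\psi}_{C^0}<\lambda s^{1/2},\qquad \norm{d^*\psi}_{L^{14}}<\lambda .
\end{equation}
In the compact case the exponents can be relaxed, the first to any number above $7/2$, but all three estimates are retained \cite[\S2.3]{JK}. Platt \cite{Platt} has obtained finer, weighted estimates for compact Kummer constructions. We show that on \emph{any} complete manifold it is enough that $\norm{\psi}_{L^2}^2$ be small compared with the volumes of balls at the curvature scale. Nothing is assumed about the ends, the injectivity radius or other norms of $\psi$. In the situation above the condition reads $\norm{\psi}_{L^2}\le\eps s^{7/2}$, and this exponent is optimal.

Our second main result, Theorem~\ref{kummer}, carries out the generalised Kummer construction for flat $G_2$-orbifolds finitely covered by $\R^k\times T^{7-k}$, for any $k$, provided the singular locus is a smooth 3-manifold with a consistent choice of local resolutions. This does not follow directly from Theorem~\ref{exist}. The singular locus is usually non-compact, and the torsion created by gluing does not decay along it. For $k=1$ the problem is dealt with in \cite{KN} by resolving the cross-section first. For larger $k$ there are different asymptotic models in different directions, and they interact. We write the correction as a sum of terms indexed by subspaces $W\subset\R^7$, each invariant along $W$ and square-integrable across it. The product of terms of types $W$ and $W'$ has type $W\cap W'$, so the terms can be found one at a time using only $L^2$ theory. The bookkeeping is modelled on cluster expansions in many-body problems and on Joyce's treatment of quasi-ALE metrics \cite[Ch.~9]{J}. Its first step produces hyper-K\"ahler metrics of the kind constructed by Biquard and Minerbe \cite{BM}. As in the examples of \cite{KN}, the components of the singular locus must be disjoint; we do not treat intersecting strata.

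The examples with growth of orders $1,\dots,6$ are given in \S\ref{examples}. The constants in Theorem~\ref{kummer} do not depend on the size of the torus. We use this in \S\ref{pull} to obtain complete metrics of orders $1,\dots,5$ as limits of holonomy $G_2$ metrics on a single compact manifold.

\section{Preliminaries}

\subsection{Closed $G_2$-structures}\label{g2}

We take $G_2\subset SO(7)$ to be the group of linear maps preserving
\[
\varphi_0=dx^{123}+dx^{145}+dx^{167}+dx^{246}-dx^{257}-dx^{347}-dx^{356}.
\]
A \emph{$G_2$-structure} is a 3-form $\varphi$ pointwise isomorphic to $\varphi_0$. It determines a metric, a Hodge star with $*^2=1$, and a 4-form $\Theta(\varphi)=*\varphi$. It is \emph{torsion-free} if $\varphi$ and $\Theta(\varphi)$ are closed. The restricted holonomy group is then $G_2$ or one of the subgroups $SU(3)$, $SU(2)$, $\{1\}$, each of which fixes a non-zero vector \cite[Theorem~10.2.1]{J}.

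We need the following facts from \cite{Bryant} and \cite[Ch.~10]{J}. There is an orthogonal splitting $\Lambda^2=\Lambda^2_7\oplus\Lambda^2_{14}$ with $*(b\wedge\varphi)=2b_7-b_{14}$, and $\theta\mapsto *(\theta\wedge*\varphi)$ is a multiple of an isometry $\Lambda^1\to\Lambda^2_7$. The derivative of $\Theta$ has the form
\begin{equation}\label{DTheta}
D\Theta_\varphi(\chi)=-{*\chi}+f_\chi\,{*\varphi}+\theta_\chi\wedge\varphi,
\end{equation}
where the function $f_\chi$ and the 1-form $\theta_\chi$ are pointwise linear in $\chi$. If $d\varphi=0$ then $*d\Theta(\varphi)\in\Lambda^2_{14}$, and the scalar curvature is a fixed negative multiple of $|\nabla\varphi|^2$. In particular
\begin{equation}\label{scal}
|\nabla\varphi|^2\le C|\Rm| .
\end{equation}

A \emph{closed pair} consists of a smooth closed 3-form and a smooth closed 4-form. If $\varphi$ is a $G_2$-structure, the \emph{defect} of the closed pair $(\varphi,\Psi)$ is
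\[
\cE(\varphi,\Psi)=\Theta(\varphi)-\Psi .
\]
If the defect vanishes then $\varphi$ is torsion-free.

Suppose that $M$ is, outside a compact set, a cylinder $\R_{>0}\times X$ with $X$ compact, and let $t$ be the first coordinate. A tensor \emph{decays exponentially} if for some $a>0$ it and all its derivatives are $O(e^{-at})$. A $G_2$-structure is \emph{EAC} if it differs by such a tensor from a translation-invariant $G_2$-structure inducing a product metric.

\subsection{Local H\"older norms on complete manifolds}

Let $M$ be a complete connected Riemannian 7-manifold. A \emph{scale function} is a positive function $w$ with Lipschitz constant at most $\kappa$ such that $|\Rm|\le\kappa w^{-2}$. Here $\kappa\le10^{-3}$ is an absolute constant, chosen so small that the following holds. The map $\exp_x$ is a local diffeomorphism on the ball of radius $100w(x)$, and the pulled-back metric, rescaled so that $w(x)=1$, is $C^1$-close to the Euclidean one in harmonic coordinates on the Euclidean ball $\BB_5$ of radius $5$ \cite{JoK}. We call this the \emph{chart at $x$}. It need not embed in $M$. Forms in the chart are rescaled so as to keep their pointwise norms. Until \S\ref{decay}, constants denoted by $C$ are absolute.

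Let $B_x=B(x,w(x))$. For a form $\xi$ put
\[
\xi^\sharp(x)=\sup_{B_x}|\xi|+w(x)^{1/2}\sup_\gamma
\frac{|\xi(\gamma(1))-\tau_\gamma\xi(\gamma(0))|}{\operatorname{length}(\gamma)^{1/2}},
\]
where $\gamma$ runs over geodesics in $B_x$ of length less than $w(x)$ and $\tau_\gamma$ is parallel transport. The Christoffel symbols in the chart at $x$ are bounded, so
\begin{equation}\label{equiv}
\xi^\sharp(x)\le C\norm{\xi}_{C^{1/2}(\BB_3)},\qquad
\norm{\xi}_{C^{1/2}(\BB_5)}\le C\sup_{B(x,10w(x))}\xi^\sharp .
\end{equation}
If the metric comes from a closed $G_2$-structure $\varphi$ then $\varphi^\sharp\le C$ by \eqref{scal}. As $\Theta$ is a smooth pointwise map commuting with parallel transport, wherever $\chi^\sharp$ is small we have
\begin{equation}\label{mult}
\bigl(D^m\Theta_{\varphi+\chi}(\xi_1,\dots,\xi_m)\bigr)^\sharp\le C_m\,\xi_1^\sharp\cdots\xi_m^\sharp .
\end{equation}

\begin{lem}\label{schauder}
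Let $a\in\{\frac12,\frac34\}$. If 3-forms $\chi\in L^2$ and $\xi\in C^a$ in a chart satisfy $d\chi=0$ and $d^*\chi=d^*\xi$ weakly, then
$\norm{\chi}_{C^a(\BB_3)}\le C\bigl(\norm{\chi}_{L^2(\BB_5)}+\norm{\xi}_{C^a(\BB_5)}\bigr)$.
\end{lem}

\begin{proof}
Let the subscript $0$ refer to the Euclidean metric. Write $\chi=d\eta$ with $d_0^*\eta=0$ and $\norm{\eta}_{L^2_1}\le C\norm{\chi}_{L^2}$. Then
\begin{equation}\label{system}
\Delta_0\eta=d_0^*\bigl((1-*_0*)d\eta+*_0{*\xi}\bigr).
\end{equation}
Since $1-*_0*$ is small in $C^1$, this is a strongly elliptic system in divergence form, and the interior Schauder estimate \cite[Ch.~5]{GM} applies.
\end{proof}

Write $Ah(x)$ for the average of a function $h\ge0$ over $B(x,20w(x))$.

\begin{lem}\label{avg}
\begin{enumerate}
\item In the chart at $x$ we have $\norm{\xi}^2_{L^2(\BB_5)}\le CA(|\xi|^2)(x)$.
\item If $y\in B(x,10w(x))$ then $\xi^\sharp(y)^2\le CA((\xi^\sharp)^2)(x)$.
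\item $\int_MAh\le C\int_Mh$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) we count geodesics as in \cite[\S4]{CGT}. Let $r=20w(x)$, and let $N(y,r)$ be the number of vectors of length less than $r$ in $\exp_x^{-1}(y)$. For $y,y'\in B(x,r)$, lifting a path from $y$ to $y'$ shows that $N(y,r)\le N(y',3r)$. Integration over $y'$ gives $N(y,r)\le Cr^7/\vol B(x,r)$, which implies (i).

On $B(x,100w(x))$ the function $w$ is within ten per cent of $w(x)$. By Bishop--Gromov, balls near $x$ of radius comparable to $w(x)$ have comparable volumes. This and Fubini's theorem give (iii). For (ii), subdivision shows that up to a constant factor it is enough to use geodesics of length at most $w(x)/10$ in the definition of $\xi^\sharp(y)$. Each of these, and each point of $B_y$, lies in $B_z$ for all $z$ in some ball of radius $w(x)/10$ inside $B(x,20w(x))$. Now average over that ball.
\end{proof}

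Suppose that $v=\inf_x\vol B_x$ is positive, and define a Banach norm by
\[
\norm{\xi}_w=v^{-1/2}\norm{\xi}_{L^2}+\sup\nolimits_M\xi^\sharp .
\]
Let $\Pi$ be the orthogonal projection of $L^2(\Lambda^3)$ onto the closure of $d\Omega^2_c(M)$. Then $d\Pi\xi=0$ and $d^*\Pi\xi=d^*\xi$ weakly.

\begin{prop}\label{proj}
We have $\norm{\Pi\xi}_w\le C\norm{\xi}_w$ and $\norm{(\Pi\xi)^\sharp}_{L^2}\le C\norm{\xi^\sharp}_{L^2}$.
\end{prop}

\begin{proof}
Lemma~\ref{schauder}, \eqref{equiv} and Lemma~\ref{avg}(i),(ii) give
$((\Pi\xi)^\sharp)^2\le CA\bigl(|\Pi\xi|^2+(\xi^\sharp)^2\bigr)$.
Since $\norm{\Pi\xi}_{L^2}\le\norm{\xi}_{L^2}$, the first claim follows by taking the supremum and the second by Lemma~\ref{avg}(iii).
\end{proof}

\section{Existence of complete torsion-free $G_2$-structures}

The \emph{curvature radius} $r_c(x)$ is the supremum of those $r$ for which $|\Rm|\le r^{-2}$ on $B(x,r)$. It is finite and 1-Lipschitz unless the metric is flat. A closed $G_2$-structure with flat metric is already torsion-free by \eqref{scal}, so we exclude that case.

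\begin{thm}\label{exist}
There are absolute constants $\delta_0,K>0$ with the following property. Let $\tv$ be a closed $G_2$-structure on a connected 7-manifold $M$, whose metric is complete and not flat. Let $\psi$ be a smooth 3-form with $d^*\psi=d^*\tv$, and suppose that for some $0<\delta\le\delta_0$
\begin{equation}\label{hyp}
\norm{\psi}_{L^2(M)}^2\le\delta^2\vol B(x,r_c(x))\quad\text{for all }x\in M.
\end{equation}
Then there is a smooth exact 3-form $\chi$ such that $\tv+\chi$ is a complete torsion-free $G_2$-structure and
\[
\norm{\chi}_{L^2}\le2\norm{\psi}_{L^2},\qquad \norm{\chi}_{C^0}\le K\delta^{1/17}.
\]
If $\tv$ is EAC then $\chi$ decays exponentially.
\end{thm}

\begin{rmk}
If the injectivity radius is at least $\mu s$ and $|\Rm|\le\nu s^{-2}$, then the volumes in \eqref{hyp} are at least $c(\mu,\nu)s^7$. So it suffices that $\norm{\psi}_{L^2}\le\eps(\mu,\nu)s^{7/2}$. In particular, the existence and decay assertions of \cite[Theorem~3.1]{KN} follow from the first inequality of \eqref{old} alone, and $\psi$ need not have compact support.
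\end{rmk}

\begin{rmk}
The exponent $7/2$ in this condition cannot be lowered. Fern\'andez \cite{F} found a closed $G_2$-structure $\varphi$ on a compact nilmanifold which is not a torus, and hence has no Ricci-flat metric. For $\tv=\psi=s^3\varphi$, the injectivity radius, the curvature and $\norm{\psi}_{L^2}$ are proportional to $s$, $s^{-2}$ and $s^{7/2}$ respectively.
\end{rmk}

We shall deduce the theorem from the next proposition, which is also the form in which it is used in \S\ref{construct}. All norms in it are those of $\varphi$.

\begin{prop}\label{core}
There is an absolute constant $\eps>0$ as follows. Let $\varphi$ be a complete closed $G_2$-structure and $w$ a scale function with $v>0$. Let $(\varphi',\Psi)$ be a closed pair with defect $e$, such that $(\varphi'-\varphi)^\sharp\le\eps$ and $\norm{e}_w\le\eps$. Then there is a smooth exact $\chi$ such that $\varphi'+\chi$ is torsion-free and
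\[
\norm{\chi}_w\le C\norm{e}_w,\qquad \norm{\chi}_{L^2}\le2\norm{e}_{L^2},\qquad
\norm{\chi^\sharp}_{L^2}\le C\norm{e^\sharp}_{L^2}.
\]
\end{prop}

\subsection{The fixed point problem}

The equation we solve is a variant of the one in \cite[Theorem~10.3.7]{J}. Joyce shows by integration by parts that its solutions are torsion-free. The following localised form of his argument needs no information about the ends.

\begin{lem}\label{gauge}
There is an absolute constant $\eps_1>0$ as follows. Let $\varphi$ be a complete closed $G_2$-structure, and $(\hat\varphi,\Psi)$ a closed pair with $|\hat\varphi-\varphi|\le\eps_1$ and $|\Psi-*\varphi|\le\eps_1$. If
\[
d\Theta(\hat\varphi)=df\wedge\Psi+d\theta\wedge\varphi
\]
for a smooth function $f$ and a smooth 1-form $\theta\in L^2$, then $\hat\varphi$ is torsion-free.
\end{lem}

\begin{proof}
Put $b=d\theta$ and $c=*(df\wedge*\varphi)\in\Lambda^2_7$. Then
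$*d\Theta(\hat\varphi)=c+2b_7-b_{14}+O(\eps_1|c|)$.
As $\hat\varphi$ is closed, $d\Theta(\hat\varphi)$ has no component of type $7$ with respect to $\hat\varphi$. Hence $|c+2b_7|\le C\eps_1(|b|+|c|)$, so that $c=-2b_7+O(\eps_1|b|)$. The 5-form $\Xi=b\wedge\varphi+2\,df\wedge\Psi$ is closed, $|\Xi|\le C|b|$, and
\[
*(b\wedge\Xi)=2|b_7|^2-|b_{14}|^2+2\langle b_7,c\rangle+O(\eps_1|b|^2)\le-\tfrac12|b|^2 .
\]
For compactly supported $\rho$, Stokes' theorem applied to $\rho^2\theta\wedge\Xi$ therefore gives
\[
\norm{\rho b}_{L^2}\le C\sup|d\rho|\,\norm{\theta}_{L^2}.
\]
By completeness we may let $\rho\to1$ with $\sup|d\rho|\to0$. Thus $b=0$, and then $c=0$.
\end{proof}

In the setting of Proposition~\ref{core} define
\[
Q(\chi)=\Theta(\varphi'+\chi)-\Theta(\varphi')-D\Theta_\varphi(\chi)-f_\chi(\Psi-*\varphi).
\]
By \eqref{DTheta},
\begin{equation}\label{identity}
\Theta(\varphi'+\chi)-(1+f_\chi)\Psi-\theta_\chi\wedge\varphi=e+Q(\chi)-*\chi .
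\end{equation}
Let $C_1\ge1$ be the constant of Proposition~\ref{proj}. We have $Q(0)=0$ and $(\Psi-*\varphi)^\sharp\le C\eps$. By \eqref{mult}, if $\eps$ is small enough then for $\chi_1^\sharp,\chi_2^\sharp\le2C_1\eps$
\begin{equation}\label{lip}
|Q(\chi_1)-Q(\chi_2)|\le C\eps|\chi_1-\chi_2|,\qquad
(Q(\chi_1)-Q(\chi_2))^\sharp\le C\eps(\chi_1-\chi_2)^\sharp,
\end{equation}
with $C\eps\le1/(2C_1)$. Thus $\chi\mapsto\Pi{*}(e+Q(\chi))$ is a contraction of the ball $\norm{\chi}_w\le2C_1\norm{e}_w$, and the iterates
\begin{equation}\label{iterate}
\chi_0=0,\qquad\chi_{j+1}=\Pi{*}(e+Q(\chi_j))
\end{equation}
converge to a fixed point $\chi$. Clearly $\norm{\chi}_{L^2}\le\norm{e}_{L^2}+\frac12\norm{\chi}_{L^2}$. By induction $\norm{\chi_j^\sharp}_{L^2}\le2C_1\norm{e^\sharp}_{L^2}$, and Fatou's lemma passes this bound to $\chi$. So the three estimates of Proposition~\ref{core} hold. By the properties of $\Pi$, both $\chi$ and the 4-form \eqref{identity} are weakly closed.

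\subsection{Regularity}

In a chart, $\chi=d\eta$ where $\eta\in C^{1,1/2}$ solves \eqref{system} with $*\xi=e+Q(d\eta)$. This quasilinear system in divergence form has smooth coefficients, and is strongly elliptic by \eqref{lip} for small $\eps$. Difference quotients and Schauder estimates show that $\eta$ is smooth, with interior bounds on all derivatives in terms of those of the coefficients. We may then write $Q(\chi)=\bigl(\int_0^1DQ_{t\chi}\,dt\bigr)\chi$ and regard the system as linear. For $0<r\le w(x)$ this gives
\begin{equation}\label{higher}
r^\ell|\nabla^\ell\chi|(x)\le C_\ell\Bigl(\chi^\sharp(x)+\sum_{j\le\ell+1}r^j\sup_{B(x,r)}|\nabla^je|\Bigr),
\end{equation}
where $C_\ell$ depends only on bounds over $B(x,r)$ for finitely many of the quantities $r^{j+2}|\nabla^j\Rm|$ and $r^j|\nabla^j(\varphi,\varphi',\Psi)|$.

Lemma~\ref{gauge} and \eqref{identity} now show that $\varphi'+\chi$ is torsion-free. Since $\chi$ lies in the closure of $d\Omega_c^2$, it pairs to zero with every compactly supported closed 4-form, and so is exact by Poincar\'e duality. This proves Proposition~\ref{core}.

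We turn to Theorem~\ref{exist}, where we may assume $\psi\ne0$. Take $w=\kappa r_c$. By \eqref{hyp} and Bishop--Gromov, $v>0$ and $v^{-1/2}\norm{\psi}_{L^2}\le C\delta$. The form $\psi'=\Pi\psi$ satisfies $d\psi'=0$ and $d^*\psi'=d^*\tv$, so it is smooth. In each chart $\norm{\psi'}_{L^2(\BB_5)}\le C\delta$ by Lemma~\ref{avg}(i), while $\tv$ is bounded in $C^1$ by \eqref{scal}. Lemma~\ref{schauder} with $\xi=\tv$ gives $\norm{\psi'}_{C^{3/4}(\BB_3)}\le C$. The interpolation inequality
\[
\norm{\psi'}_{C^{1/2}(\BB_3)}\le C\norm{\psi'}_{L^2(\BB_3)}^{1/17}\norm{\psi'}_{C^{3/4}(\BB_3)}^{16/17}
\]
then shows that $\norm{\psi'}_w\le C\delta^{1/17}$. Apply Proposition~\ref{core} with $\varphi=\varphi'=\tv$ and $\Psi=*(\tv-\psi')$, so that $e=*\psi'$. This proves everything in the theorem except its last sentence.

\subsection{Exponential decay}\label{decay}

We use a hole-filling argument.

\begin{lem}\label{hole}
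On an EAC end, let $\chi$ be a closed 3-form and $\beta$ a closed 4-form, both smooth and in $L^2$, with $|{*\chi}+\beta|\le\frac12|\chi|+Ce^{-at}$ for some $a>0$. Then $I(T)=\int_{t>T}|\chi|^2$ tends to zero exponentially.
\end{lem}

\begin{proof}
The periods of a closed form are controlled by its $L^2$ norm on any slab $S_T=[T,T+1]\times X$. So $\chi$ and $\beta$ are exact on the end. By Hodge theory on $[0,1]\times X$, we have $\chi=d\eta_T$ on $S_T$ with $\norm{\eta_T}_{L^2}\le C\norm{\chi}_{L^2(S_T)}$. Fix a function $\rho$ equal to $0$ near $0$ and to $1$ near $1$. Let $\chi_T$ equal $0$ for $t<T$, $d(\rho(t-T)\eta_T)$ on $S_T$, and $\chi$ for $t>T+1$.

The form $\chi_T-\chi_{T'}$ is closed and compactly supported in the end, so it pairs to zero with $\beta$. Letting $T'\to\infty$ gives $\int\chi_T\wedge\beta=0$. The hypothesis implies that $*(\chi\wedge\beta)\le-\frac14|\chi|^2+Ce^{-2at}$ and $|\beta|\le\frac32|\chi|+Ce^{-at}$. Therefore
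\[
I(T+1)\le C\bigl(I(T)-I(T+1)\bigr)+Ce^{-2aT}.
\]
Thus $I(T+1)\le\frac C{C+1}I(T)+e^{-2aT}$, and the claim follows by iteration.
\end{proof}

Let $\tv$ be EAC with limit $\varphi_\infty$. Translates of the closed form $\Psi=*(\tv-\psi')$ converge to $\Theta(\varphi_\infty)$ in $L^2_{\rm loc}$, so $\Theta(\varphi_\infty)$ is closed. Lemma~\ref{hole} applies to $\psi'$ and $\Psi-\Theta(\varphi_\infty)$. All derivatives of $\psi'$ are bounded, by elliptic estimates for $d+d^*$, so interpolation shows that $e=*\psi'$ decays exponentially. Now the lemma applies to $\chi$ and the form \eqref{identity}. All derivatives of $\chi$ are bounded by \eqref{higher}, so $\chi$ decays exponentially too. Theorem~\ref{exist} is proved.

\section{Constructing complete $G_2$-manifolds from flat orbifolds}\label{construct}

\subsection{Flat orbifolds and their resolutions}

Let $\Gamma\subset G_2\ltimes\R^7$ be a discrete group whose group $G$ of linear parts is finite. Let $\Lambda$ be its subgroup of translations, of rank $7-k$. Then $\R^7/\Gamma$ is a quotient of $\R^k\times T^{7-k}$ by $G$.

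\begin{defn}
We call $\Gamma$ \emph{simple} if the fixed point set of each non-identity element is empty or an affine 3-plane, and distinct such planes are disjoint. It is \emph{normalised} if, moreover, distinct planes are at distance at least $10$ and non-zero vectors of $\Lambda$ have length at least $1$.
\end{defn}

Any simple group can be normalised by a dilation (see \S\ref{lattice}). Let $\cF$ be the set of fixed planes. For $F\in\cF$, let $\vec F$ be the parallel linear subspace, which we call its \emph{direction}, and let $r_F$ be the distance to $F$. The pointwise stabiliser of $F$ is a finite group $G_F\subset SU(2)$ acting freely on $\vec F^\perp\setminus\{0\}$.

We follow the gluing procedure of \cite{J96}. By Kronheimer \cite{Kr}, there are simply-connected complete hyper-K\"ahler 4-manifolds $Y_F$ whose end is identified with that of $\vec F^\perp/G_F$, so that the $\ell$-th derivatives of the hyper-K\"ahler structures differ by $O(r_F^{-4-\ell})$. The product $F\times Y_F$ has a torsion-free $G_2$-structure $\varphi_F$ asymptotic to $\varphi_0$. By \emph{resolution data} we mean a choice of the $Y_F$ for which each $\gamma\in\Gamma$ lifts to isomorphisms $(F\times Y_F,\varphi_F)\to(\gamma F\times Y_{\gamma F},\varphi_{\gamma F})$ that are product maps and agree with $\gamma$ on the ends.

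On the end we can write
\[
(\varphi_F,*\varphi_F)=(\varphi_0,*\varphi_0)+d\sigma_F,\qquad|\nabla^\ell\sigma_F|=O(r_F^{-3-\ell}),
\]
with $\sigma_F$ a pair of forms invariant under $\vec F$. Indeed, the differences of the K\"ahler forms can be integrated radially from infinity, and the volume form of $Y_F$ is half the square of a K\"ahler form. Extend $r_F$ to a positive smooth function on $Y_F$. By averaging we make these choices $\Gamma$-equivariant. We refer to the finitely many types of $(Y_F,\sigma_F,r_F)$ as the \emph{local models}.

Assume that $\Gamma$ is normalised, and shrink the local models by a small factor $s$. Then $r_F\ge cs$ everywhere, and $|\nabla^\ell\sigma_F|=O(s^4r_F^{-3-\ell})$ on the end. Replacing each tube $\{r_F<5\}/G_F$ by the corresponding part of $F\times Y_F$ turns $\R^7/\Gamma$ into a smooth manifold $M$. Fix a cut-off function $\rho:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define a closed pair on $M$ by
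\begin{equation}\label{glued}
\bp=(\tv_s,\Psi_s)=(\varphi_0,*\varphi_0)+\sum_Fd\bigl(\rho(r_F)\sigma_F\bigr),
\end{equation}
understood as $(\varphi_F,*\varphi_F)$ where $r_F\le1$. Its defect is supported in the regions $1\le r_F\le2$ and is $O(s^4)$ with all derivatives. Put $\bar r=\min(1,\min_Fr_F)$.

\begin{thm}\label{kummer}
Let $\Gamma$ be a normalised simple group with resolution data. There are constants $s_0,C_\ell>0$, depending only on $G$ and the local models, such that for $0<s<s_0$ the resolution $M$ has a torsion-free $G_2$-structure $\varphi_s$ with
\begin{equation}\label{final}
|\nabla^\ell(\varphi_s-\tv_s)|\le C_\ell\,s^4\,\bar r^{\,-7/2-\ell}\qquad(\ell\ge0).
\end{equation}
Its metric is complete, with bounded curvature, positive injectivity radius and volume growth of order $k$. If $\bigcap_{F\in\cF}\vec F=0$, then the holonomy is exactly $G_2$ once $s$ is small enough, depending on $\Gamma$.
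\end{thm}

Until \S\ref{hol}, all constants depend only on $G$ and the local models.

\subsection{Functions invariant along subspaces}\label{lattice}

Let $\cL$ be the finite set consisting of $0$, $\R^7$ and all intersections of directions $\vec F$. For $U\in\cL$ let $p_U$ be the orthogonal projection onto $U^\perp$. Let $\Q G$ denote the rational span of $G$ in $\operatorname{End}\R^7$.

A symmetric element $z\in\Q G$ is annihilated by a rational polynomial. Being diagonalisable, it satisfies $z\,u(z)=0$ for a rational polynomial $u$ with $u(0)=1$. The projection onto its image is then $1-u(z)\in\Q[z]z$. The projection onto $\vec F$ is the average of the linear parts of $G_F$. Taking $z=p_U+p_{U'}$, we find inductively that
\begin{equation}\label{rational}
p_U\in\Q G,\qquad p_{U\cap U'}=b\,(p_U+p_{U'})\quad\text{for some }b\in\Q G.
\end{equation}
Let $N$ be a common denominator for all these elements; it can be chosen to depend only on $G$. Since $G$ preserves $\Lambda$,
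\begin{equation}\label{index}
Np_U\Lambda\subset\Lambda\cap U^\perp\subset p_U\Lambda .
\end{equation}
So $E_U=U^\perp/p_U\Lambda$ is a flat manifold whose unit balls have volume bounded below.

The planes with a given direction $P$ form a bounded number of $\Lambda$-orbits. Indeed, if $x,x'$ are fixed by elements with the same linear part $g$, whose fixed space is $P$, then $(1-g)(x-x')\in\Lambda$, and hence $|G|\,p_P(x-x')\in\Lambda$. Also, the projection onto $(\vec F+\vec F')^\perp$ lies in $\Q G$, so the distances from $F$ to the $\Lambda$-translates of $F'$ form a closed discrete set. These two facts do not use normalisation, and they show that it can be achieved by a dilation.

For a function $a\ge0$ on $\R^7$ put $a^{(R)}(x)=\sup_{B(x,R)}a$. If $a$ is invariant under $U+\Lambda$, define
\[
\norm{a}_U=\norm{a^{(1)}}_{L^2(E_U)}.
\]
Covering a ball by unit balls gives $\norm{a^{(R)}}_U\le C_R\norm{a}_U$. For a direction $P$, let $1_P$ be the indicator function of the union of the tubes $\{r_F<4\}$ with $\vec F=P$, and let $1_{\R^7}=1$. In either case $\norm{1_P}_P\le C$.

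\begin{lem}\label{product}
For $U,U'\in\cL$ we have $\norm{aa'}_{U\cap U'}\le C\norm{a}_U\norm{a'}_{U'}$.
\end{lem}

\begin{proof}
Let $W=U\cap U'$. We have $a^{(1)}(x)^2\le C\int(a^{(2)})^2$, the integral being over the unit ball about the image of $x$ in $E_U$, and similarly for $a'$. By Fubini's theorem it suffices to bound the volume of the set of $x\in E_W$ whose images lie in given unit balls of $E_U$ and $E_{U'}$. After translating by a point of this set, we may suppose that $p_Ux$ and $p_{U'}x$ are within distance $2$ of $p_U\Lambda$ and $p_{U'}\Lambda$. By \eqref{rational}, $p_Wx$ is then within bounded distance of $N^{-2}p_W\Lambda$. This lattice has at most $N^{14}$ points in $E_W$.
\end{proof}

\subsection{Partial resolutions}

For $W\in\cL$ let
\[
\cF_W=\{F\in\cF:\vec F\supset W\},\qquad
\Gamma_W=\{\gamma\in\Gamma:\gamma x-x\in W^\perp\text{ for all }x\}.
\]
An element with fixed plane $F$ belongs to $\Gamma_W$ exactly when $F\in\cF_W$. So the resolution data define a resolution $M_W=W\times X_W$ of $\R^7/\Gamma_W$, with a $W$-invariant closed pair $\bp_W$ as in \eqref{glued} and a function $\bar r_W$. In particular $M_0=M$, and $M_{\R^7}$ is flat $\R^7$. Let $\bar M_W$ be the quotient of $M_W$ by a unit cubic lattice in $W$.

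The metric of $\bp_W$ satisfies $|\nabla^j\Rm|\le C_j\bar r_W^{-2-j}$. An element $\gamma\in\Gamma$ without fixed points moves every point by at least $1/|G|$, because $\gamma^{|G|}$ is a non-zero translation. Hence for a small constant $c$ the function $w=c\,\bar r_W$ is a scale function on $\bar M_W$, the injectivity radius at $x$ exceeds $100w(x)$, and $\vol B_x$ is comparable to $\bar r_W(x)^7$. In particular $v\ge C^{-1}s^7$.

We shall need forms which become $\Gamma_W$-invariant only after summation. A \emph{$W$-form} consists of a form on
$O_W=\R^7\setminus\bigcup_{F\in\cF_W}\{r_F\le\frac12\}$
and a form on $N_F=\{r_F<1\}\subset F\times Y_F$ for each $F\in\cF_W$, such that the first is the pull-back of the second where $\frac12<r_F<1$. An element of $\Gamma$ with linear part $g$ takes $W$-forms to $gW$-forms, and forms on $M_W$ are the same as $\Gamma_W$-invariant $W$-forms.

Let $Z_W$ be the disjoint union of the sets $\{r_F<\frac34\}\subset N_F$ and the part of $O_W$ where $r_F\ge\frac34$ for all $F\in\cF_W$. Define $\pi:Z_W\to\R^7$ as the projection to $F$ on the former and the inclusion on the latter. For $c$ small, each ball $B(z,100w(z))$ lies in $O_W$ or in one $N_F$. So for a $W$-form $\xi$ the function $\xi^\sharp$ is defined on $Z_W$, and we put
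\[
[\xi](x)=\norm{\xi^\sharp}_{L^2(\pi^{-1}B(x,1))}\qquad(x\in\R^7).
\]
The sets $\pi^{-1}B(x,1)$ have bounded volume. The local estimate of Lemma~\ref{avg}(ii) gives
\begin{equation}\label{pointwise}
\xi^\sharp(z)\le C\,\bar r_W(z)^{-7/2}\,[\xi](\pi z).
\end{equation}
If $\xi$ is invariant under $W$, $\Lambda$ and $\Gamma_W$, then
\begin{equation}\label{compare}
C^{-1}\norm{\xi^\sharp}_{L^2(\bar M_W)}\le\norm{[\xi]}_W\le C\norm{\xi^\sharp}_{L^2(\bar M_W)} .
\end{equation}
To see this, let $m=\pi_*((\xi^\sharp)^2\vol)$. It is the product of Lebesgue measure on $W$ and a measure on $W^\perp$, and $m(B(x,1))\le[\xi]^{(1)}(x)^2\le m(B(x,2))$. By Fubini's theorem $\norm{[\xi]}_W^2$ is comparable to the mass of $W^\perp/p_W\Lambda$. This is comparable to the mass of $W^\perp/\Gamma_W$, since $\Lambda\cap W^\perp$ has bounded index in $\Gamma_W$ and, by \eqref{index}, in $p_W\Lambda$.

For $U\supset W$ we turn a $U$-form $\xi$ into a $W$-form $T_{WU}\xi$ by changing it only on the tubes $\{r_F<2\}$ with $F\in\cF_W\setminus\cF_U$. There we pull $\xi$ back by the map
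\[
c_F(x+y)=x+(1-\rho(|y|))y\qquad(x\in F,\ y\in\vec F^\perp).
\]
Where $r_F\le1$ this map is the projection to $F$, so it is defined on $N_F$ as well. The operators $T_{WU}$ commute with $d$ and with translations in $W$, and the family of them is $\Gamma$-equivariant.

On the whole tube $\{r_F<5\}$ the metric of $\bp_U$ is flat and $\bar r_U=1$. Moreover $c_F$, as a map from the resolved tube to $\R^7$, has all covariant derivatives bounded independently of $s$. So on $\{r_F<3\}$ the function $(T_{WU}\xi)^\sharp$ is bounded by a constant times nearby values of $\xi^\sharp$, which \eqref{pointwise} controls without any loss in $s$. Outside these tubes $(T_{WU}\xi)^\sharp=\xi^\sharp$. Therefore
\begin{equation}\label{transplant}
[T_{WU}\xi]\le C\,[\xi]^{(5)} .
\end{equation}

We use the same notation for pairs of forms. The existence of $\varphi_s$ will follow from the next result.

\begin{prop}\label{cluster}
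For all sufficiently small $s$ there are $W$-invariant closed pairs $\zeta_W$ on $M_W$, for $W\in\cL$, such that $\gamma_*\zeta_W=\zeta_{gW}$ whenever $\gamma\in\Gamma$ has linear part $g$, and
\begin{enumerate}
\item $\cE\bigl(\bp_W+\sum_{U\supset W}T_{WU}\zeta_U\bigr)=0$, the sum including $U=W$;
\item $\norm{[\zeta_W]}_W\le Cs^4$;
\item $|\nabla^\ell\zeta_W|\le C_\ell\,s^4\,\bar r_W^{\,-7/2-\ell}$ for all $\ell\ge0$.
\end{enumerate}
\end{prop}

By the properties of $c_F$, if $\zeta_U$ satisfies (iii) then $T_{WU}\zeta_U$ satisfies the same bounds with $\bar r_W$ in place of $\bar r_U$. So (i) for $W=0$ gives a torsion-free $G_2$-structure $\varphi_s$ on $M$ satisfying \eqref{final}.

\subsection{Proof of Proposition \ref{cluster}}

We use descending induction on $\dim W$, starting from $\zeta_{\R^7}=0$. Let $W\ne\R^7$. For $U\supsetneq W$ put $\xi_U=T_{WU}\zeta_U$, and let
\[
(\varphi',\Psi)=\bp_W+\sum_{U\supsetneq W}\xi_U,\qquad e=\cE(\varphi',\Psi).
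\]
The terms of the sum are invariant under $W$ and $\Lambda$, and are permuted by $\Gamma_W$. So $(\varphi',\Psi)$ is a closed pair on $\bar M_W$. By (iii) we have $\xi_U^\sharp\le Cs^{1/2}$, and the chain rule gives
\begin{equation}\label{ederiv}
|\nabla^je|\le C_j\,s^4\,\bar r_W^{\,-7/2-j}.
\end{equation}
The main point is to show that
\begin{equation}\label{eL2}
\norm{[e]}_W\le Cs^4 .
\end{equation}

For a set $S$ of subspaces $U\supsetneq W$ in $\cL$, consider the mixed difference
\[
\Delta_S=\sum_{S'\subset S}(-1)^{|S\setminus S'|}\,\cE\Bigl(\bp_W+\sum_{U\in S'}\xi_U\Bigr).
\]
By inclusion--exclusion,
\begin{equation}\label{incl}
\cE\Bigl(\bp_W+\sum_{U\in S}\xi_U\Bigr)=\sum_{S'\subset S}\Delta_{S'} .
\end{equation}
For $S\ne\emptyset$ the form $\Delta_S$ is the integral over $[0,1]^S$ of the $|S|$-th derivative of $\cE$ in the directions $\xi_U$. By \eqref{mult},
\begin{equation}\label{mixed}
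\Delta_\emptyset^\sharp\le Cs^4,\qquad \Delta_S^\sharp\le C\prod_{U\in S}\xi_U^\sharp\quad(S\ne\emptyset).
\end{equation}

Fix $z\in Z_W$. If $r_F(z)<3$ for some $F\in\cF_W$, necessarily unique, put $P=\vec F$. Otherwise put $P=\R^7$. For $V\in\cL$ with $W\subset V\subset P$, let $D_V$ be the sum of those $\Delta_S$ for which $P\cap\bigcap_{U\in S}U=V$. Then $e=\sum_VD_V$.

Suppose that $W\subsetneq V\subset P$. The ball $B_z$ meets no tube $\{r_{F'}\le2\}$ with $F'\in\cF_W\setminus\cF_V$. So on $B_z$ we have $\bp_W=\bp_V$, and $\xi_U=T_{VU}\zeta_U$ for every $U\supset V$. By \eqref{incl}, equation (i) for $V$ says that
\[
\sum_{V\subset V'\subset P}D_{V'}=0\quad\text{on }B_z .
\]
As this holds for every such $V$, descending induction shows that $D_V=0$ on $B_z$ for all $V\ne W$. Thus
\[
e=D_W\quad\text{on }B_z .
\]

Now let $z$ range over $\pi^{-1}B(x,1)$. Each $P$ that occurs has $1_P(x)=1$. In each product in \eqref{mixed} we estimate one factor in $L^2$ and the others by \eqref{pointwise}. With \eqref{transplant} this gives
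\[
[e]\le C\sum_{P,S}c_S\,1_P\prod_{U\in S}[\zeta_U]^{(6)},
\]
where $c_\emptyset=s^4$, $c_S=s^{-7(|S|-1)/2}$ for $S\ne\emptyset$, and the sum is over the pairs with $P\cap\bigcap_{U\in S}U=W$. By Lemma~\ref{product} and (ii), a term with $|S|=n\ge1$ has $\norm{\cdot}_W$-norm at most
\[
Cs^{4n-7(n-1)/2}=Cs^{4+(n-1)/2}\le Cs^4 .
\]
The term with $S=\emptyset$ occurs only if $P=W$, and its norm is also at most $Cs^4$. This proves \eqref{eL2}.

By \eqref{compare} we have $\norm{e^\sharp}_{L^2(\bar M_W)}\le Cs^4$. With \eqref{ederiv} and $v\ge C^{-1}s^7$, this gives $\norm{e}_w\le Cs^{1/2}$. For small $s$ we may therefore apply Proposition~\ref{core} on $\bar M_W$, with $\varphi$ the 3-form of $\bp_W$. Let $\chi$ be the resulting form and set
\[
\zeta_W=\bigl(\chi,\ \Theta(\varphi'+\chi)-\Psi\bigr).
\]
This pair is closed, because $\varphi'+\chi$ is torsion-free, and it satisfies (i). Its second component is $e+\Theta(\varphi'+\chi)-\Theta(\varphi')$. So $\zeta_W^\sharp\le C(e^\sharp+\chi^\sharp)$ and $\norm{\zeta_W^\sharp}_{L^2(\bar M_W)}\le Cs^4$. Lemma~\ref{avg}(ii) gives $\chi^\sharp\le Cs^4\bar r_W^{-7/2}$, and (iii) follows from \eqref{higher} and \eqref{ederiv}.

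It remains to check the symmetries. The projection $\Pi$ commutes with translations in $W$, so the iterates \eqref{iterate} and their limit are $W$-invariant. On invariant forms, $\Pi$ is the projection onto the closure of the differentials of invariant 2-forms with compact support in $X_W$. This description does not involve the lattice chosen in $W$. Hence $\zeta_W$ is canonically determined by $\bp_W$ and $(\varphi',\Psi)$. The isomorphism $M_W\to M_{gW}$ induced by $\gamma\in\Gamma$ preserves these data, so it takes $\zeta_W$ to $\zeta_{gW}$. In particular $\zeta_W$ is $\Lambda$-invariant, and (ii) follows from \eqref{compare}. \qed

\subsection{Volume growth and holonomy}\label{hol}

We prove the remaining assertions of Theorem~\ref{kummer} for \emph{any} torsion-free $\varphi_s$ satisfying \eqref{final}.

For small $s$ the metric of $\varphi_s$ is uniformly equivalent to that of $\tv_s$, and has bounded curvature. So it is complete, and its unit balls have volumes bounded above and below. In particular its injectivity radius is positive \cite{CGT}. As $M$ is quasi-isometric to $\R^7/\Gamma$, the volume growth has order $k$.

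Suppose that the holonomy is not $G_2$ for a sequence of values $s\to0$. Fix $x_0\in\R^7$ outside the tubes $\{r_F\le2\}$. By \S\ref{g2} there is a unit vector $u_s$ at the image of $x_0$ whose parallel translates are all annihilated by the curvature. We may assume that $u_s\to u\in\R^7$, with $|u|=1$. We claim that $u\in\vec F$ for every $F\in\cF$, which is impossible if $\bigcap\vec F=0$.

Choose a point $y$ of the unscaled model $Y_F$ where the curvature is non-zero. Transport $u_s$ along a fixed path in $\{\bar r=1\}$ to $\{r_F=1\}$, then radially inwards until $r_F$ is a large fixed multiple of $s$, and then along a rescaled fixed path to $y$. By \eqref{final} the Levi-Civita connections of $\varphi_s$ and $\tv_s$ differ by $O(s^4\bar r^{-9/2})$, which has integral $O(s^{1/2})$ along this path. The metric of $\tv_s$ is within $O(s^4)$ of the flat one on the first part of the path, and is a product on the rest. Hence the length of the $Y_F$-component of the transported vector tends to $|p_{\vec F}u|$.

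By \eqref{final} again, the rescaled curvature at the endpoint converges to that of $F\times Y_F$. One of the limiting curvature endomorphisms is a non-zero element of $\mathfrak{su}(2)$, so it is invertible on $T_yY_F$. Therefore $p_{\vec F}u=0$. This proves the claim, and with it Theorem~\ref{kummer}.

\section{Examples}\label{examples}

\begin{thm}\label{growth}
For each $k\in\{1,\dots,6\}$ there is a complete simply-connected 7-manifold with holonomy equal to $G_2$, bounded curvature, positive injectivity radius and volume growth of order $k$.
\end{thm}

The complement of the fixed planes in $\R^7$ is simply-connected, as are the $Y_F$. By van Kampen's theorem, $\pi_1(M)$ is the quotient of $\Gamma$ by the subgroup generated by the $G_F$. So by Theorem~\ref{kummer} it suffices to find, for each $k$, a simple group with resolution data which is generated by elements with fixed points and has $\bigcap\vec F=0$.

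\subsection{Growth of orders $1$ to $5$}\label{five}

We use the involutions from one of Joyce's compact examples \cite[\S12.3]{J}:
\begin{align*}
\alpha(x)&=(x_1,\,x_2,\,x_3,\,-x_4,\,-x_5,\,-x_6,\,-x_7),\\
\beta(x)&=(x_1,\,-x_2,\,-x_3,\,x_4,\,x_5,\,\tfrac12-x_6,\,-x_7),\\
\gamma(x)&=(-x_1,\,x_2,\,-x_3,\,x_4,\,-x_5,\,x_6,\,\tfrac12-x_7).
\end{align*}
They preserve $\varphi_0$, and their translation parts involve only two coordinates. For $L\in[1,\infty]^5$, let $\Lambda(L)$ be generated by $e_6$, $e_7$ and those $L_ie_i$ with $L_i<\infty$. Let $\Gamma(L)$ be generated by $\Lambda(L)$, $\alpha$, $\beta$ and $\gamma$. The three involutions commute modulo $\Z e_6+\Z e_7$. So $G\cong\Z_2^3$, the translation subgroup is $\Lambda(L)$, and $k$ is the number of infinite entries of $L$.

Modulo integers, $\alpha\beta$ and $\alpha\beta\gamma$ translate $x_6$ by $\frac12$, while $\alpha\gamma$ and $\beta\gamma$ translate $x_7$ by $\frac12$. No element of their cosets has a fixed point. The fixed planes in the cosets of $\alpha$, $\beta$ and $\gamma$ are as follows.
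\[
\begin{array}{c|c|l}
\text{coset}&\text{direction}&\text{position}\\ \hline
\alpha&\langle e_1,e_2,e_3\rangle&x_6\in\frac12\Z,\quad x_7\in\frac12\Z\\[2pt]
\beta&\langle e_1,e_4,e_5\rangle&x_6\in\frac14+\frac12\Z,\quad x_7\in\frac12\Z\\[2pt]
\gamma&\langle e_2,e_4,e_6\rangle&x_7\in\frac14+\frac12\Z
\end{array}
\]
Distinct planes are at distance at least $\frac14$. So $\Gamma(L)$ is simple, and dilation by $40$ normalises it for every $L$. The three directions have zero intersection. Each coordinate is reversed by one of $\alpha,\beta,\gamma$, so each generator of $\Lambda(L)$ is a product of two involutions in $\Gamma(L)$. Thus $\Gamma(L)$ is generated by elements with fixed points.

Every $G_F$ is $\{\pm1\}$, and we take $Y_F$ to be an Eguchi--Hanson space. It suffices to choose it for one plane in each orbit, invariantly under the stabiliser. From the last column of the table, the stabiliser of a plane of type $\alpha$ or $\beta$ is generated by $G_F$ and translations along $F$, so any choice will do. For a plane of type $\gamma$ the stabiliser lies in the cosets of $\langle\gamma,\alpha\beta\rangle$, whose linear parts fix $e_6$. They therefore act unitarily on $\vec F^\perp$, for the complex structure given by the cross product with $e_6$. We take the blow-up of $\vec F^\perp/\{\pm1\}$ in this complex structure, with its $U(2)$-invariant Eguchi--Hanson metric.

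This gives resolution data whose local models do not depend on $L$, and proves Theorem~\ref{growth} for $1\le k\le5$. We denote the resolution by $M(L)$.

\subsection{Growth of order $6$}

Identify $\R^7$ with $\R\times\CC^3$ so that $\varphi_0=dt\wedge\omega+\operatorname{Re}(dz_1\wedge dz_2\wedge dz_3)$, where $\omega$ is the standard K\"ahler form. The involutions
\[
(t,z)\mapsto(-t,\bar z),\qquad(t,z)\mapsto(1-t,e^{2\pi i/3}\bar z)
\]
preserve $\varphi_0$ and generate an infinite dihedral group $\Gamma$. Here $G$ has order $6$ and $\Lambda$ is generated by $t\mapsto t+3$, so $k=6$. The fixed planes are $F_j=\{j/2\}\times e^{\pi ij/3}\R^3$ for $j\in\Z$. They are disjoint, and $\vec F_0\cap\vec F_1=0$. The stabiliser of $F_j$ is just $G_{F_j}=\{\pm1\}$, so any Eguchi--Hanson spaces for $F_0$ and $F_1$ give resolution data. This completes the proof of Theorem~\ref{growth}.

\begin{rmk}
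In all these examples some component of the singular locus is non-compact, and by \eqref{final} the curvature does not decay along its resolution. In particular, the metrics of order $6$ are not asymptotically locally conical, unlike those of \cite{BGGG,FHN1,FHN2}.
\end{rmk}

\section{Pulling apart a $G_2$-manifold in several directions}\label{pull}

For $L\in[1,\infty)^5$ the $M(L)$ form a smooth family of compact simply-connected manifolds, so they are all diffeomorphic to one manifold $M$. Joyce's theorem gives holonomy $G_2$ metrics on $M(L)$ for $s$ below a threshold depending on $L$, since the $L^2$ norm of the defect grows with the singular locus. Kovalev and Nordstr\"om \cite[\S6]{KN} showed how to stretch one circle of such an orbifold with $s$ fixed. The uniformity in Theorem~\ref{kummer} lets us stretch five circles at unrelated rates.

\begin{thm}
There is an $s_1>0$ such that for $0<s<s_1$ and every $L\in[1,\infty)^5$ the manifold $M\cong M(L)$ has a torsion-free $G_2$-structure $\varphi_{s,L}$ with holonomy $G_2$, satisfying \eqref{final} with constants independent of $L$.

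Fix such an $s$ and $k\in\{1,\dots,5\}$. Given any sequence in which $L_1,\dots,L_k\to\infty$ and the other entries equal $1$, a subsequence of $(M,\varphi_{s,L})$ converges smoothly, in the pointed sense, to a complete manifold with holonomy $G_2$ and volume growth of order $k$.
\end{thm}

\begin{proof}
Neither $G$ nor the local models depend on $L$, so Theorem~\ref{kummer} gives $\varphi_{s,L}$ with uniform constants. A torsion-free $G_2$-structure on a compact manifold with finite fundamental group has holonomy $G_2$ \cite[Proposition~10.2.2]{J}.

Let $L^\infty$ be the limit of the sequence. As base point take the image of a fixed point of $\R^7$ lying outside the tubes for $\Gamma(L^\infty)$. Any bounded region about it in $(M(L^\infty),\tv_s)$ is isomorphic to the corresponding region of $(M(L),\tv_s)$ once $L_1,\dots,L_k$ are large. By \eqref{final} and the Arzel\`a--Ascoli theorem, a subsequence of the $\varphi_{s,L}$ converges smoothly on compact sets to a torsion-free $G_2$-structure on $M(L^\infty)$ satisfying \eqref{final}. By \S\ref{hol}, applied to the five groups $\Gamma(L^\infty)$, it has the stated properties if $s_1$ is small enough.
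\end{proof}

\begin{thebibliography}{99}

\bibitem{BM} O. Biquard and V. Minerbe, \emph{A Kummer construction for gravitational instantons}, Comm. Math. Phys. \textbf{308} (2011), 773--794.

\bibitem{BGGG} A. Brandhuber, J. Gomis, S. Gubser and S. Gukov, \emph{Gauge theory at large $N$ and new $G_2$ holonomy metrics}, Nuclear Phys. B \textbf{611} (2001), 179--204.

\bibitem{Bryant} R. Bryant, \emph{Some remarks on $G_2$-structures}, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

\bibitem{BS} R. Bryant and S. Salamon, \emph{On the construction of some complete metrics with exceptional holonomy}, Duke Math. J. \textbf{58} (1989), 829--850.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982), 15--53.

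\bibitem{F} M. Fern\'andez, \emph{An example of a compact calibrated manifold associated with the exceptional Lie group $G_2$}, J. Differential Geom. \textbf{26} (1987), 367--370.

\bibitem{FHN1} L. Foscolo, M. Haskins and J. Nordstr\"om, \emph{Complete noncompact $G_2$-manifolds from asymptotically conical Calabi--Yau 3-folds}, Duke Math. J. \textbf{170} (2021), 3323--3416.

\bibitem{FHN2} L. Foscolo, M. Haskins and J. Nordstr\"om, \emph{Complete noncompact $G_2$-manifolds with ALC asymptotics}, arXiv:2604.14704.

\bibitem{GM} M. Giaquinta and L. Martinazzi, \emph{An introduction to the regularity theory for elliptic systems, harmonic maps and minimal graphs}, 2nd ed., Edizioni della Normale, 2012.

\bibitem{GPP} G. Gibbons, D. Page and C. Pope, \emph{Einstein metrics on $S^3$, $\R^3$ and $\R^4$ bundles}, Comm. Math. Phys. \textbf{127} (1990), 529--553.

\bibitem{JoK} J. Jost and H. Karcher, \emph{Geometrische Methoden zur Gewinnung von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math. \textbf{40} (1982), 27--77.

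\bibitem{J96} D. Joyce, \emph{Compact Riemannian 7-manifolds with holonomy $G_2$. I, II}, J. Differential Geom. \textbf{43} (1996), 291--328, 329--375.

\bibitem{J} D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{JK} D. Joyce and S. Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. \textbf{117} (2021), 255--343.

\bibitem{KN} A. Kovalev and J. Nordstr\"om, \emph{Asymptotically cylindrical 7-manifolds of holonomy $G_2$ with applications to compact irreducible $G_2$-manifolds}, Ann. Global Anal. Geom. \textbf{38} (2010), 221--257.

\bibitem{Kr} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. \textbf{29} (1989), 665--683.

\bibitem{Platt} D. Platt, \emph{Improved estimates for $G_2$-structures on the generalised Kummer construction}, arXiv:2011.00482.

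\bibitem{Wang} Y. Wang, \emph{Ricci-flat manifolds of generalized ALG asymptotics}, arXiv:2212.11267.

\end{thebibliography}

\end{document}
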